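\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\ratio}{ratio}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\suc}{succ}
\DeclareMathOperator{\val}{val}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\ctp}{\ensuremath{\mathsf{CTP}}}

\begin{document}

\title{Sequential Testing on Unreliable Roads:\\
The Canadian Traveller Problem is Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the stochastic Canadian traveller problem, each edge of a known undirected graph is open independently with a given probability, and its state is learned only by visiting an endpoint. We wish to walk from $s$ to $t$ at minimum expected cost. This is sequential testing with routing costs, where the components under test are the roads themselves. Series systems with routing costs admit a constant-factor approximation, and it has long been open whether this problem does too.
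We prove that approximating the optimal cost is PSPACE-hard within every constant and NP-hard within every power of $\log n$. Under the randomized exponential time hypothesis, no polynomial-time algorithm achieves ratio $n^{c\log\log\log n/\log\log n}$, for some constant $c>0$. Moreover, unless $\mathrm{PSPACE}=\mathrm{MA}$, constant-factor policies cannot always be represented by polynomial-size circuits. All results hold with unit lengths, maximum degree three, and probabilities in $\{\frac12,1\}$. They follow from a general gap amplification theorem for the ratio of cost to success probability.
\end{abstract}

\section{Introduction}
After a storm, a repair crew has to drive from its depot to a damaged site. It has a map, and it knows how likely each road is to be passable, but it can inspect a road only by driving to one of its ends. Which route should it try, and when should it turn back? If roads fail independently and the objective is the expected distance driven, this is the stochastic \emph{Canadian traveller problem} (\ctp), which goes back to Papadimitriou and Yannakakis~\cite{PY91}.

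The crew is solving a sequential testing problem. It inspects random components until it has found a working path, and it pays for the travel between inspections. For series systems such problems are well understood. Harris, Nagarajan and Tan~\cite{HNT25} showed that, under any subadditive cost for batches of tests, a good policy can be assembled from two oracles, one of which minimizes the ratio of cost to the probability of finishing. For routing costs their method gives a $9.5$-approximation. A constant factor is also known when all tests are made on one trip, which is a special case of \ctp~\cite{vES18}. One would like such guarantees for richer systems, and under routing costs the most natural system is the road network itself.

Here much less is known. Solving \ctp{} exactly is PSPACE-hard~\cite{FSBW13}, but the gap in that reduction is exponentially small. The best general approximation ratio we know of is $2n+1$ on $n$ vertices, and it comes from an algorithm that ignores the probabilities~\cite{Wes08,FSBW13}. Whether good approximations exist is a long-standing question; see the discussions in~\cite{NK08,FSBW13}.

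This paper answers the question negatively. We rule out constant and polylogarithmic ratios, and under the exponential time hypothesis we obtain an almost polynomial lower bound. We also show that the difficulty goes beyond finding a good policy: under a standard assumption, a good policy need not have a short description.

\subsection{Problem Definition}
An instance of \ctp{} is an undirected graph $G$ on $n$ vertices, with a start $s$ and a target $t$. Each edge $e$ has a non-negative length and is \emph{open} with probability $p_e$, independently of the other edges. Edge states are drawn once and never change. On visiting a vertex, the traveller sees the states of all incident edges. She may walk along open edges in either direction, and pays the length of an edge every time she uses it. A \emph{policy} chooses her next edge from what she has seen, possibly at random. We write $\opt(G)$ for the minimum expected distance walked by a policy that always reaches $t$.

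An \emph{$\alpha$-approximation algorithm} computes each move in polynomial time from the instance and the history, and walks an expected distance of at most $\alpha\cdot\opt(G)$. An \emph{$\alpha$-estimate} is a number between $\opt(G)$ and $\alpha\cdot\opt(G)$. Logarithms are to base two.

\subsubsection{Plain instances}
We call an edge \emph{sure} if $p_e=1$ and a \emph{coin edge} if $p_e=\frac12$. Our lower bounds use only the following instances.

\begin{definition}[Plain instance]
An instance is plain if all lengths are $1$, all degrees are at most $3$, every edge is sure or a coin edge, and some $s$--$t$ path consists of sure edges.
\end{definition}

Because of the sure path, no convention is needed for outcomes in which $t$ is unreachable.

\subsubsection{The gap problem}
One decision problem will cover both algorithms and estimates.

\begin{definition}[$g$-gap problem]\label{def:gap}
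Let $g=g(n)\ge 4$. Given a plain instance $G$ and a number $K>0$, distinguish between the following cases.
\begin{itemize}
\item Yes: $\opt(G)\le K$.
\item No: every policy has probability at most $\frac12$ of reaching $t$ within distance $gK$.
\end{itemize}
\end{definition}

\subsection{Results and Techniques}
Our first result gives three lower bounds under successively stronger assumptions.

\begin{theorem}\label{thm:main}
Even on plain instances, \ctp{} has no $\alpha$-approximation algorithm for:
\begin{enumerate}
\item[(a)] $\alpha=\log^d n$, where $d$ is any constant, unless $\mathrm{NP}\subseteq\mathrm{BPP}$;
\item[(b)] $\alpha=2^{\log^{1-\epsilon}n}$, where $\epsilon\in(0,1)$ is any constant, unless $\mathrm{NP}$ has randomized quasi-polynomial time algorithms;
\item[(c)] $\alpha=n^{c\log\log\log n/\log\log n}$, where $c>0$ is an absolute constant, unless the randomized exponential time hypothesis fails.\footnote{This hypothesis asserts that 3-SAT on $v$ variables cannot be decided with bounded error in time $2^{o(v)}$.}
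\end{enumerate}
The same bounds hold for $\alpha$-estimates. In case (a), computing an $\alpha$-estimate is NP-hard.
\end{theorem}

For constant factors, the problem retains the full complexity of its exact version.

\begin{theorem}\label{thm:pspace}
For every constant $C\ge1$, computing a $C$-estimate on plain instances is PSPACE-hard. There is no $C$-approximation algorithm unless $\mathrm{PSPACE}=\mathrm{BPP}$.
\end{theorem}

The same reduction limits what can be achieved with unlimited planning time. Say that a Boolean circuit computes a policy if it maps the current vertex and the edge states seen so far to the next move.

\begin{theorem}\label{thm:circuits}
Suppose that, for some constant $C$, every plain instance $G$ has a policy of expected cost at most $C\cdot\opt(G)$ that is computed by a circuit of size $n^{O(1)}$. Then $\mathrm{PSPACE}=\mathrm{MA}$.
\end{theorem}

The proofs pass through a directed model, the \emph{toll network}, in which travel is replaced by one-time payments. We track two quantities: the optimal expected cost, and the least ratio of expected cost to success probability among policies that may give up. The second is an adaptive analogue of the ratio problem in~\cite{HNT25}. Our amplification theorem (\S\ref{sec:amp}) takes any gap between these quantities and raises it to the $k$th power, on a plain instance whose size is exponential in $k$. It has two ingredients.
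\begin{itemize}
\item \emph{A product.} We replace every toll of one network by a copy of another. Upper bounds on expected cost multiply, and so do lower bounds on the ratio.
\item \emph{One-way valves.} We simulate an arc by many parallel undirected paths, nearly all of which are blocked close to the same end. An open path is cheap to find from that end and expensive to find from the other.
\end{itemize}

We then supply two initial gaps (\S\ref{sec:apps}).
\begin{itemize}
\item \emph{A logarithmic gap from set cover.} A direct encoding fails, because a search usually ends before the last few elements matter. It resembles min-sum set cover, which has a $4$-approximation~\cite{FLT04}. We instead link many copies of the instance in a critical branching process. If even one element per copy is missed, the process dies out.
\item \emph{A constant gap from stochastic satisfiability.} Here the policy buys literals in the order of the quantifiers. An entrance fee makes giving up pointless, so that the ratio equals the expected cost.
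\end{itemize}

We do not determine whether the best ratio for \ctp{} is $n^{o(1)}$ or polynomial in $n$.

\subsection{Related Work}
The closest earlier result is the PSPACE-hardness of exact \ctp{} by Fried, Shimony, Benbassat and Wenner~\cite{FSBW13}, which strengthened the \#P-hardness in~\cite{PY91}. They use a chain with two lanes per variable, as we do in \S\ref{sec:ssat}. They also have gadgets that force a direction of travel, but the traveller emerges from one of these only with exponentially small probability. Our valves work differently and are crossed with probability close to one.

Exact algorithms are known for disjoint paths and for a version of the problem on directed acyclic graphs~\cite{NK08,BFS09}. Van Ee and Sitters~\cite{vES18} proved NP-hardness on series-parallel graphs and studied the adaptivity gap. Much other work concerns competitive ratios against adversarial blockages, e.g.~\cite{Wes08}. Lower bounds there compare with a traveller who knows all edge states, so they do not limit approximation of the optimal policy. We know of no earlier super-constant hardness for undirected graphs with independent edges.

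Sequential testing is surveyed in~\cite{Unl04}. Testing connectivity at additive cost, where any edge can be tested at any time, is a different problem; see~\cite{HPS26} for recent references.

Amplifying a gap by substituting a graph into its own edges is a classical idea, used for longest paths by Karger, Motwani and Ramkumar~\cite{KMR97}. Pricing an interruptible random process so that no stopping rule makes a profit underlies index policies for search~\cite{Wei79,DTW03}. Our product lemma combines these two ideas.

\subsection{Preliminaries on Set Cover and Stochastic Satisfiability}
We use two published hardness results. For a set cover instance in which every element lies in some set, let $\tau$ denote the size of a smallest cover.

\begin{theorem}[\cite{RS97,DS14}]\label{thm:sc}
There is a constant $c_0>0$ such that, given a set cover instance with $N$ elements and at most $N$ sets, and an integer $\kappa\ge 1$, it is NP-hard to distinguish $\tau\le\kappa$ from $\tau\ge c_0\kappa\log N$.
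\end{theorem}

Duplicating elements does not change $\tau$. This is why we may take $N$ to be at least the number of sets, and we also assume that $N$ is a power of two.

A \emph{stochastic formula} $\phi$ has $M$ clauses, each with at most three literals, over ordered variables $x_1,\dots,x_r$. Each variable is \emph{existential} or \emph{random}. Random variables are independent fair bits. A \emph{strategy} sets each existential variable as a function of the random variables that precede it. Let $\val(\phi)$ be the largest expected number of clauses satisfied by a strategy. The next theorem is the gap form of the hardness of MAX SSAT.

\begin{theorem}[\cite{CFLS97}]\label{thm:ssat}
There is a constant $\delta\in(0,1)$ such that, given a stochastic formula $\phi$ and $\theta\in[0,1]$, it is PSPACE-hard to distinguish $\val(\phi)\ge\theta M$ from $\val(\phi)\le(\theta-\delta)M$.
\end{theorem}

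\section{Gap Amplification}\label{sec:amp}
A \emph{toll network} $H$ is a directed acyclic multigraph with distinct terminals $s$ and $t$. Its arcs are of three kinds: \emph{free}, \emph{coin} and \emph{toll}. We require an $s$--$t$ path with no coin arcs, and write $|H|$ for the number of arcs.

Initially only $s$ is \emph{reached}. In one move, a policy tries a previously untried arc whose tail is reached. A free arc costs nothing and succeeds. A coin arc costs nothing and succeeds with probability $\frac12$, independently. A toll arc costs $1$ and succeeds. When an arc succeeds, its head becomes reached and stays so. A policy may be randomized and may stop at any time.

Let $\cost(\pi)$ be the expected payment of policy $\pi$, and $\suc(\pi)$ the probability that it reaches $t$. Define
\[
\opt(H)=\min_{\pi:\ \suc(\pi)=1}\cost(\pi),
\qquad
\ratio(H)=\min_{\pi:\ \suc(\pi)>0}\frac{\cost(\pi)}{\suc(\pi)}.
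\]
A randomized policy is a mixture of deterministic ones, so both minima are attained by deterministic policies. Clearly $\ratio(H)\le\opt(H)\le|H|$. This section proves the following.

\begin{theorem}\label{thm:amp}
Given a toll network $H$ with $|H|\ge5$, a number $Y\ge1$ and an integer $k\ge1$, one can construct a plain instance $G$ of size $|H|^{O(k)}$ and a number $K$ with these properties.
\begin{enumerate}
\item[(i)] If $\opt(H)\le Y$, then $\opt(G)\le K$.
\item[(ii)] If $\ratio(H)\ge\gamma Y$ for some $\gamma>0$, then every policy on $G$ has probability at most $\frac12$ of reaching $t$ within distance $\frac{\gamma^k}{30}K$.
\end{enumerate}
The construction is deterministic and takes time polynomial in its input and output.
\end{theorem}

\paragraph{The product.}
For toll networks $H$ and $F$, form $H\circ F$ as follows. Delete each toll arc $a=(u,v)$ of $H$ and add a new copy $F_a$ of $F$, with terminals $s_a$ and $t_a$. Join it to $H$ by free arcs $(u,s_a)$ and $(t_a,v)$. The result is a toll network, and
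\begin{equation}\label{eq:size}
|H\circ F|+2\le(|H|+2)(|F|+2).
\end{equation}

\paragraph{Why expected cost is not enough.}
Let $F$ be a coin arc in parallel with a path of two toll arcs, and let $H$ consist of $r$ parallel toll arcs. Then $\opt(F)=\opt(H)=1$. In $H\circ F$, however, we can try all $r$ coins before paying anything, so $\opt(H\circ F)=2^{1-r}$. A policy can gain by abandoning copies that start badly. The ratio accounts for this freedom.

\begin{lemma}\label{lem:product}
For all toll networks $H$ and $F$,
\[
\opt(H\circ F)\le\opt(H)\cdot\opt(F)
\quad\text{and}\quad
\ratio(H\circ F)\ge\ratio(H)\cdot\ratio(F).
\]
\end{lemma}
\begin{proof}
For the first inequality, follow an optimal policy for $H$. Whenever it pays for an arc $a$, cross $F_a$ with an optimal policy for $F$. The decision to pay for $a$ is independent of the coins in $F_a$, so each payment is replaced by an expected cost of $\opt(F)$.

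For the second, fix a policy $\pi$ on $H\circ F$. Let $c_a$ be its expected payment inside $F_a$, and let $z_a$ be the probability that it reaches $t_a$.

For each $a$, we obtain a randomized policy on $F$ by sampling all coins outside $F_a$ privately, running $\pi$, and carrying out its moves inside $F_a$ on $F$. These moves are legal because $F_a$ can be entered only at $s_a$. This policy has cost $c_a$ and success probability $z_a$. Hence $c_a\ge\ratio(F)\cdot z_a$.

Next we obtain a policy on $H$. Sample the coins inside all copies privately and run $\pi$. Copy its moves on the free and coin arcs of $H$, and pay for the toll arc $a$ when $\pi$ reaches $t_a$. By induction on time, every vertex of $H$ reached by $\pi$ is also reached by the new policy, and so all its moves are legal. Its cost is $\sum_a z_a$ and it succeeds whenever $\pi$ does. Therefore
\[
\cost(\pi)=\sum_a c_a\ \ge\ \ratio(F)\sum_a z_a\ \ge\ \ratio(F)\cdot\ratio(H)\cdot\suc(\pi).\qedhere
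\]
\end{proof}

\subsection{From Tolls to Travel}
A traveller differs from a toll policy in two ways. She can move against the direction of an arc, and she pays again when she retraces her steps. One gadget handles both differences.

\begin{lemma}\label{lem:travel}
From a toll network $H$ with $m=|H|\ge5$, one can construct in polynomial time a plain instance $G$ with $O(m^9)$ vertices and a number $\Lambda>0$ such that:
\begin{enumerate}
\item[(i)] $\opt(G)\le\Lambda\,(2\opt(H)+13)$;
\item[(ii)] if a policy on $G$ stops after a bounded number of steps and reaches $t$ with probability $z$, then its expected distance is at least $\Lambda\cdot\ratio(H)\cdot z$.
\end{enumerate}
\end{lemma}

\paragraph{The construction.}
Choose $Q=2^b$ with $m^3\le Q<2m^3$, and put
\[
R=mQ,\qquad \Lambda=m^3Q=m^2R.
\]
Replace each vertex $v$ of $H$ by a path $P_v$ of sure edges. It has one vertex, called a \emph{port}, for each arc incident to $v$. The paths $P_s$ and $P_t$ each get one more vertex, and these are the start and target of $G$. Join start to target by a new path of $m\Lambda$ sure edges, the \emph{bypass}.

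Replace each arc $a=(u,v)$ by a \emph{valve} with the following parts.
\begin{itemize}
\item An \emph{entry rail} $x_1,\dots,x_R$ and an \emph{exit rail} $y_1,\dots,y_R$. Both are paths of sure edges.
\item An \emph{entry edge} from the port of $a$ on $P_u$ to $x_1$. It is a coin edge if $a$ is a coin arc, and is sure otherwise.
\item A sure \emph{exit edge} from $y_1$ to the port of $a$ on $P_v$.
\item For each $j\le R$, a path from $x_j$ to $y_j$, called a \emph{rung}. It begins with a \emph{lead-in}, which has $m^3$ sure edges if $a$ is a toll arc and one sure edge otherwise. Next comes a \emph{barrier} of $b$ coin edges. It ends with a \emph{lead-out} of $m^4$ sure edges.
\end{itemize}
The instance is plain. It has $mR=O(m^5)$ rungs of length $O(m^4)$, and $O(m^9)$ vertices in all. Call a barrier \emph{open} if all its edges are open, which happens with probability $1/Q$.

\begin{proof}[Proof of Lemma~\ref{lem:travel}(i)]
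The traveller imitates an optimal policy for $H$, returning to the start after each move. To try $a=(u,v)$, she walks to the port of $a$ on $P_u$ through valves that she has already crossed. If the entry edge is closed, the move fails. Otherwise she goes along the entry rail and tries the rungs in order, turning back on each rung at its first closed edge. When she finds an open barrier she continues to $P_v$, and the move succeeds. If no barrier of the valve is open, she abandons the imitation, returns to the start and takes the bypass. Once the policy for $H$ reaches $t$, she walks to the target. We split her distance into three parts.

\emph{Failed rungs.} In each valve that she enters, she tries fewer than $Q$ failed rungs in expectation. Each costs at most $2(m^3+b)$ in a toll valve and $2(1+b)$ in any other. The expected total is at most
\[
2m^3Q\cdot\opt(H)+2(b+1)Qm\ \le\ 2\Lambda\cdot\opt(H)+\Lambda,
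\]
because $2(b+1)\le 4+6\log m\le m^2$ for $m\ge5$.

\emph{The bypass.} She abandons the imitation with probability at most $m(1-1/Q)^R\le me^{-m}$. This contributes at most $m^2e^{-m}\Lambda\le\Lambda$.

\emph{Everything else.} Crossing a valve by a given rung takes at most $2R+m^3+b+m^4\le4R$ steps. The paths $P_v$ have $2m+2$ vertices in total. Apart from failed rungs, each outward trip therefore has length at most $4mR+2m+2\le5mR$. There are at most $m$ round trips and one final trip to the target, for a total of at most $10m^2R+5mR\le11\Lambda$.

Adding the three parts gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:travel}(ii)]
Fix such a policy $\sigma$. A rung is \emph{probed} when the traveller first visits a vertex of its barrier. The probe is \emph{forward} if she arrives by the lead-in and \emph{backward} if she arrives by the lead-out. It is \emph{lucky} if the barrier is open. She sees no edge of a barrier before probing it. So the event that a given rung is probed in a given direction is independent of its barrier, and conditioned on this event the probe is lucky with probability $1/Q$.

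A forward probe requires walking the whole lead-in, and a backward probe requires walking the whole lead-out. These paths are edge-disjoint from each other and from the bypass. Let $X$ count the lucky forward probes in toll valves, and let $X'$ count all lucky backward probes. The expected distance is then at least
\[
m^3Q\,\E[X]+m^4Q\,\E[X']+m\Lambda\Pr[\text{she walks the whole bypass}].
\]
Say that she \emph{escapes} when she makes a lucky backward probe or has walked the whole bypass. Let $\beta$ be the probability of an escape. Since $m^3Q=\Lambda$,
\begin{equation}\label{eq:distance}
\E[\text{distance}]\ \ge\ \Lambda\,\E[X]+m\Lambda\beta.
\end{equation}

Two facts hold at all times before an escape.
\begin{enumerate}
\item[(A)] She first arrives at an entry rail through its entry edge. The only other way is to cross a barrier from the exit side before ever visiting its lead-in, and that involves a lucky backward probe.
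\item[(B)] For $v\ne s$, her first visit to $P_v$ is preceded by a lucky forward probe in the valve of an arc entering $v$. Indeed, she does not arrive by the bypass, and by (A) she does not arrive by an entry edge. So she comes from an exit rail, which she must first have entered through a rung. The barrier of that rung is open, and its probe was not backward.
\end{enumerate}

Now define a policy $\pi$ on $H$. It samples all barrier edges privately and simulates $\sigma$ until the traveller stops or escapes. When she first sees the entry edge of a coin arc, $\pi$ tries that arc and uses the outcome as the state of the edge. When she first makes a lucky forward probe in the valve of a free or toll arc, $\pi$ tries that arc.

We check by induction on time that these moves are legal, and that $\pi$ has reached $v$ whenever she has visited $P_v$. Consider an arc $a=(u,v)$. By (A), she visits $P_u$ no later than she sees the entry edge of $a$ or makes a forward probe in its valve. So $u$ is reached when $\pi$ tries $a$. If $a$ is a coin arc, a forward probe also implies that its entry edge is open, and hence that $a$ succeeded. Thus $v$ is reached after any lucky forward probe in the valve of $a$, and (B) completes the induction.

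It follows that $\cost(\pi)\le\E[X]$ and $\suc(\pi)\ge z-\beta$. Hence $\E[X]\ge\ratio(H)\cdot(z-\beta)$. Substituting into \eqref{eq:distance} and using $m\ge\ratio(H)$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Let $H_1=H$ and $H_{j+1}=H\circ H_j$. By \eqref{eq:size}, $|H_k|\le(|H|+2)^k$. Apply Lemma~\ref{lem:travel} to $H_k$ and set $K=15\Lambda Y^k$.

If $\opt(H)\le Y$, then Lemma~\ref{lem:product} gives $\opt(H_k)\le Y^k$. So $\opt(G)\le\Lambda(2Y^k+13)\le K$.

If $\ratio(H)\ge\gamma Y$, then $\ratio(H_k)\ge\gamma^kY^k$. Stop any policy on $G$ after $\lfloor\gamma^kK/30\rfloor$ steps, and let $z$ be the probability that it has reached $t$. Lemma~\ref{lem:travel}(ii) gives
\[
\frac{\gamma^kK}{30}\ \ge\ \Lambda\gamma^kY^kz\ =\ \frac{\gamma^kK}{15}\,z,
\]
so $z\le\frac12$.
\end{proof}

\section{Applications}\label{sec:apps}
To use Theorem~\ref{thm:amp}, we need networks on which it is hard to distinguish $\opt(H)\le Y$ from $\ratio(H)\ge\gamma Y$. Table~\ref{tab:gaps} lists the two families built in this section.

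\begin{table}[h]
\centering
\caption{Initial gaps for toll networks.}\label{tab:gaps}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Source problem} & \textbf{Hardness} & \textbf{Size of $H$} & \textbf{Gap $\gamma$}\\
\midrule
Set cover & NP & $N^{O(1)}$ & $(c_0/10)\log N$\\
Stochastic satisfiability & PSPACE & $M^{O(1)}$ & $1+\delta^2/126$\\
\bottomrule
\end{tabular}
\end{table}

We use two abbreviations. An \emph{arc of toll $c$} is a path of $c$ toll arcs. A \emph{chance arc of probability $2^{-j}$} is a path of $j$ coin arcs. We may assume that a policy treats each such path as a single move. Tolls can be postponed until the last one on the path is due, and dropped if that never happens. A path of coins can be followed as far as it goes as soon as its first arc is tried; the position of a failure then serves only as private randomness. Neither change raises the cost or lowers the success probability.

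\subsection{Set Cover}
\begin{lemma}\label{lem:sc}
Consider a set cover instance with $N$ elements and at most $N$ sets, where $N$ is a power of two, and let $J=2N^2$. One can construct in polynomial time a toll network $H$ with
\[
\tfrac12\,\tau J^2\ \le\ \ratio(H)\ \le\ \opt(H)\ \le\ 5\,\tau J^2.
\]
\end{lemma}

\paragraph{The network.}
A \emph{station} has a hub, a vertex for each set, and a vertex for each element. A toll arc leads from the hub to each set, and free arcs lead from each set to its elements. Reaching all $N$ elements of a station therefore costs at least $\tau$.

Let $W=J^2$. A \emph{block} consists of $J$ layers with $W$ stations each. For $j<J$, every element vertex in layer $j$ has a chance arc of probability $1/(NW)$ to every hub in layer $j+1$. Every element vertex in layer $J$ has a chance arc of probability $1/(NJ)$ to $t$. One hub in layer $1$ receives a free arc from $s$.

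The network $H$ consists of $4NJ$ blocks, disjoint except for $s$ and $t$, together with a \emph{default arc} $(s,t)$ of toll $NJ^2$. All probabilities are powers of $\frac12$, and $|H|=N^{O(1)}$. Before the last layer, a fully covered station has exactly one successful outgoing chance arc in expectation. This is the sense in which the process is critical.

\begin{proof}[Proof of the lower bound in Lemma~\ref{lem:sc}]
Fix a policy, and consider one station at the end of a run. Let $h\in\{0,1\}$ indicate whether its hub is reached. Let $f$ be the fraction of its elements that are reached, and $c$ the amount paid in it. Then
\begin{equation}\label{eq:station}
f\le h,\qquad c\ge f,\qquad c\ge\tau f-N\tau(h-f).
\end{equation}
The first two inequalities hold because reaching any element requires the hub and at least one toll. For the third, there are three cases. If $h=0$, both sides are zero. If $f=1$, then $c\ge\tau$. Otherwise $h-f\ge1/N$, so the right side is at most zero.

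Let $h_j$, $f_j$ and $c_j$ be the expected sums of these quantities over all stations in layer $j$ of all blocks. In expectation, at most $NWf_j$ chance arcs are tried from layer $j<J$, and each succeeds with probability $1/(NW)$. Therefore
\begin{equation}\label{eq:monotone}
f_{j+1}\le h_{j+1}\le f_j.
\end{equation}

Put $L=J/2=N^2$, and note that $L\ge N\tau$. The second inequality of \eqref{eq:station}, with \eqref{eq:monotone}, bounds the cost of the first $L$ layers:
\[
\sum_{j=1}^{L}c_j\ \ge\ Lf_L\ \ge\ N\tau f_L.
\]
The third inequality, with \eqref{eq:monotone}, bounds the cost of the other layers:
\[
\sum_{j=L+1}^{J}c_j\ \ge\ \sum_{j=L+1}^{J}\bigl(\tau f_j-N\tau(f_{j-1}-f_j)\bigr)\ \ge\ \tau Lf_J-N\tau f_L.
\]
So the expected payment in the stations is at least $\tau Lf_J$.

Let $\beta$ be the probability of paying for the default arc. Some chance arc into $t$ succeeds with probability at most $Nf_J/(NJ)=f_J/J$. The policy thus succeeds with probability at most $f_J/J+\beta$, while its cost is at least
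\[
\tau Lf_J+NJ^2\beta\ \ge\ \tfrac12\tau J^2\,(f_J/J+\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Lemma~\ref{lem:sc}]
Process the blocks one at a time until $t$ is reached, and pay for the default arc if they all fail. Within a block, proceed layer by layer. At each reached hub, buy a minimum cover, reach all the elements, and try all their chance arcs.

To analyze one block, sample all its chance arcs in advance. For a hub $u$ and a hub $v$ in the next layer, let $B(u,v)$ be the number of successful chance arcs from the station of $u$ to $v$. These are independent binomial variables with mean $1/W$ and variance at most $1/W$. In layer $1$, let $Z(u)=1$ for the hub joined to $s$ and $Z(u)=0$ for the others. In later layers define
\[
Z(v)=\sum_u Z(u)B(u,v),
\]
where $u$ ranges over the previous layer. The policy reaches $v$ exactly when $Z(v)\ge1$.

Let $T_j=\sum_u Z(u)$ and $S_j=\sum_u Z(u)^2$, with both sums over layer $j$. Given the values in layer $j$, those in layer $j+1$ are independent, each with mean $T_j/W$ and variance at most $S_j/W$. Hence $\E[T_j]=1$ for all $j$, and
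\[
\E[T_{j+1}^2]\le\E[T_j^2]+\E[S_j],
\qquad
\E[S_{j+1}]\le\E[S_j]+\E[T_j^2]/W.
\]
Since $T_1=S_1=1$ and $W=J^2$, induction gives
\[
\E[T_j^2]\le2j\quad\text{and}\quad\E[S_j]\le1+j^2/W\le2
\qquad\text{for all } j\le J.
\]

For a hub $u$ in the last layer, let $B(u)$ count the successful chance arcs from its station to $t$. It has mean $1/J$ and variance at most $1/J$. The block succeeds exactly when $Z^*=\sum_u Z(u)B(u)$ is positive. We have $\E[Z^*]=1/J$ and
\[
\E[(Z^*)^2]\ \le\ \frac{\E[T_J^2]}{J^2}+\frac{\E[S_J]}{J}\ \le\ \frac4J.
\]
By Cauchy--Schwarz, $\Pr[Z^*>0]\ge\E[Z^*]^2/\E[(Z^*)^2]\ge1/(4J)$.

The expected cost of processing a block is at most $\tau\sum_j\E[T_j]=\tau J$. Whether a block is processed depends only on earlier blocks, and the expected number processed is at most $4J$. All $4NJ$ blocks fail with probability at most $e^{-N}$. The total expected cost is at most $4\tau J^2+e^{-N}NJ^2\le5\tau J^2$.
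\end{proof}

For the instances of Theorem~\ref{thm:sc}, take $Y=5\kappa J^2$. If $\tau\le\kappa$, then $\opt(H)\le Y$. If $\tau\ge c_0\kappa\log N$, then $\ratio(H)\ge\gamma Y$ with $\gamma=(c_0/10)\log N$. This is the first row of Table~\ref{tab:gaps}.

\subsection{Stochastic Satisfiability}\label{sec:ssat}
We first show how to turn a lower bound on expected cost into a lower bound on the ratio.

\begin{lemma}\label{lem:fee}
Suppose the toll network $F$ has an $s$--$t$ path with no coin arcs and total toll at most $P$, a positive integer. Form $H$ by adding a new start, joined to the old one by an arc of toll $P$. Then $\ratio(H)=\opt(H)=P+\opt(F)$.
\end{lemma}
\begin{proof}
Clearly $\ratio(H)\le\opt(H)=P+\opt(F)$. Consider a deterministic policy with success probability $z>0$. Its first move pays $P$. Let $c$ be its expected payment after that. If we complete every unsuccessful run along the coin-free path, we get a policy for $F$ that always succeeds. Hence $c+(1-z)P\ge\opt(F)$, and
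\[
P+c\ \ge\ zP+\opt(F)\ \ge\ z\,(P+\opt(F)).\qedhere
\]
\end{proof}

\paragraph{The network.}
Let $\phi$ be a stochastic formula, and let $d_i$ be the number of clauses in which $x_i$ occurs. We may assume $d_i\ge1$, and we have $\sum_i d_i\le3M$. Put $\epsilon=\delta/14$, and choose a power of two $D$ with $M/\epsilon\le D<2M/\epsilon$.

The network $F$ has vertices $s=v_0,v_1,\dots,v_r$ and $t$, a vertex for each literal, and a vertex for each clause. Its arcs are as follows.
\begin{itemize}
\item If $x_i$ is existential, arcs of toll $d_i$ lead from $v_{i-1}$ to both $x_i$ and $\bar x_i$.
\item If $x_i$ is random, a coin arc leads from $v_{i-1}$ to $x_i$, and an arc of toll $d_i$ leads from $v_{i-1}$ to $\bar x_i$. We regard $x_i$ as true when its coin succeeds.
\item Free arcs lead from each literal of $x_i$ to $v_i$ and to the clauses containing that literal.
\item Each clause has a chance arc of probability $1/D$ to $t$.
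\item A default arc of toll $D$ leads from $v_r$ to $t$.
\end{itemize}
Reaching only the true literal of each variable has expected cost
\[
A=\sum_{x_i\text{ existential}}d_i+\frac12\sum_{x_i\text{ random}}d_i\ \le\ 3M.
\]

\begin{lemma}\label{lem:ssat}
We have $D+A-\val(\phi)-6\epsilon M\ \le\ \opt(F)\ \le\ D+A-\val(\phi)+\epsilon M/2$.
\end{lemma}
\begin{proof}
For the upper bound, follow an optimal strategy for $\phi$ and pass through the true literals to $v_r$, at expected cost $A$. Then try the chance arcs of all satisfied clauses, and pay $D$ if they all fail. If $k$ clauses are satisfied, this last step has expected cost
\[
D(1-1/D)^k\ \le\ D-k+\frac{k^2}{2D}\ \le\ D-k+\frac{\epsilon M}{2}.
\]
Since $\E[k]=\val(\phi)$, the upper bound follows.

For the lower bound, fix an optimal deterministic policy. Sample the coins $\omega$ of all random variables in advance. Consider the run on $\omega$ in which every clause arc that is tried fails. This run must reach $v_r$ and pay for the default arc. Let $c(\omega)\le6M$ be the rest of its payment, and let $k(\omega)\le M$ be the number of clause arcs it tries. Given $\omega$, the actual run equals this one with probability $(1-1/D)^{k(\omega)}\ge1-k(\omega)/D$. Therefore
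\begin{equation}\label{eq:ssat}
\opt(F)\ \ge\ \E\bigl[(D+c(\omega))(1-k(\omega)/D)\bigr]\ \ge\ D+\E[c(\omega)-k(\omega)]-6\epsilon M.
\end{equation}

We read an assignment from this run. Random variables take their values from $\omega$. For an existential variable $x_i$, we declare true whichever of its literals is reached first. Until then $v_i$ is not reached, so no coin of a later variable has been tried. The assignment is therefore produced by a valid strategy. If it satisfies $\mathrm{sat}(\omega)$ clauses, then $\E[\mathrm{sat}(\omega)]\le\val(\phi)$.

Let $I(\omega)$ be the set of indices $i$ for which the false literal of $x_i$ is reached. The run pays $d_i$ for the true literal of each existential variable, and for $\bar x_i$ when $x_i$ is random and false. Call the sum of these payments $A(\omega)$, so that $\E[A(\omega)]=A$. A false literal can be reached only by paying a further $d_i$. Thus
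\[
c(\omega)=A(\omega)+\sum_{i\in I(\omega)}d_i.
\]
A reached clause is either satisfied or contains a reached false literal, so
\[
k(\omega)\le\mathrm{sat}(\omega)+\sum_{i\in I(\omega)}d_i.
\]
Subtracting gives $\E[c(\omega)-k(\omega)]\ge A-\val(\phi)$. Together with \eqref{eq:ssat}, this proves the lower bound.
\end{proof}

The path through all negative literals and the default arc has no coin arcs, and its toll is at most $P=D+3M$. Let $H$ be the network given by Lemma~\ref{lem:fee}, and put
\[
Y=P+D+A-\theta M+\epsilon M/2.
\]
Then $1\le Y\le2D+7M\le63M/\delta$. If $\val(\phi)\ge\theta M$, then $\opt(H)\le Y$. If $\val(\phi)\le(\theta-\delta)M$, then
\[
\ratio(H)\ \ge\ Y+\delta M-\tfrac{13}{2}\epsilon M\ \ge\ Y+\frac{\delta M}{2}\ \ge\ \Bigl(1+\frac{\delta^2}{126}\Bigr)Y.
\]
This is the second row of Table~\ref{tab:gaps}.

\section{Hardness Results}
Theorem~\ref{thm:amp} reduces each problem in Table~\ref{tab:gaps} to the $g$-gap problem, provided that $g(n)\le\gamma^k/30$. The next lemma relates the gap problem to approximation. After that it only remains to choose $k$.

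\begin{lemma}\label{lem:decide}
Let $g=4\alpha$. An $\alpha$-estimate decides the $g$-gap problem. An $\alpha$-approximation algorithm yields a bounded-error randomized polynomial-time algorithm for it.
\end{lemma}
\begin{proof}
In the Yes case an $\alpha$-estimate is at most $\alpha K$. In the No case it is at least $\opt(G)\ge gK/2=2\alpha K$.

Now suppose we have an $\alpha$-approximation algorithm. If $gK\ge n$, the sure path excludes the No case. Otherwise, sample the edge states and run the algorithm for $\lfloor gK\rfloor<n$ steps. In the Yes case it reaches $t$ with probability at least $\frac34$, by Markov's inequality. In the No case it does so with probability at most $\frac12$. A constant number of independent runs separates the cases.
\end{proof}

\subsection{Almost Polynomial Hardness of Approximation}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:amp} to the set cover network. We have $\gamma=(c_0/10)\log N$, the reduction takes time $N^{O(k)}$, and
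\[
\log n=O(k\log N).
\]
By Lemma~\ref{lem:decide}, it suffices to ensure $\gamma^k\ge120\,\alpha(n)$. We may assume that $N$ is large, since instances of bounded size can be solved directly.

(a) Take $k=\lceil d\rceil+1$. The reduction runs in polynomial time. Also $\alpha(n)=O(\log^dN)$, whereas $\gamma^k=\Omega(\log^{d+1}N)$.

(b) Take $k=\lceil(\log N)^{1/\epsilon}\rceil$. The reduction runs in quasi-polynomial time. Since $\log n=O(k^{1+\epsilon})$, we have $\log\alpha(n)=O(k^{1-\epsilon^2})=o(k)$, whereas $\gamma^k\ge2^k$.

(c) Start from a 3-SAT formula on $v$ variables. Theorem~\ref{thm:sc} gives a set cover instance with $N\le v^{O(1)}$. If $N\le\sqrt v$, solve it by enumeration in time $2^{O(\sqrt v)}$. Otherwise $\log N=\Theta(\log v)$, and we take $k=\lceil\sqrt v\rceil$. Then $\log n=O(\sqrt v\log v)$, so any computation polynomial in $n$ takes time $2^{o(v)}$.

The function $x\mapsto x\log\log x/\log x$ is increasing for large $x$. Applying it to our bound on $\log n$ gives
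\[
\log\alpha(n)\ \le\ c\cdot O(\sqrt v\log\log v),
\qquad\text{whereas}\qquad
\log(\gamma^k)=\Omega(\sqrt v\log\log v).
\]
The hidden constants do not depend on $c$. For small enough $c>0$ we therefore have $\gamma^k\ge120\,\alpha(n)$, and 3-SAT can be decided in randomized time $2^{o(v)}$.
\end{proof}

\subsection{PSPACE-Hardness and the Size of Policies}
\begin{proof}[Proof of Theorem~\ref{thm:pspace}]
Apply Theorem~\ref{thm:amp} to the network of \S\ref{sec:ssat}, with a constant $k$ such that $(1+\delta^2/126)^k\ge120C$. The reduction runs in polynomial time, so the $4C$-gap problem is PSPACE-hard. Both claims now follow from Lemma~\ref{lem:decide}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
We give a Merlin--Arthur protocol for the $4C$-gap problem. If $4CK\ge n$, Arthur accepts, since the No case is excluded. Otherwise Merlin sends a circuit of the assumed polynomial size. Arthur then samples the edge states and follows the circuit for $\lfloor4CK\rfloor$ steps. He accepts if it reaches $t$ without making an illegal move.

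In the Yes case, Merlin can send a circuit whose policy has expected cost at most $CK$, and Arthur accepts with probability at least $\frac34$. In the No case, he accepts any circuit with probability at most $\frac12$. Repeating the simulation gives the usual error bounds. So a PSPACE-hard gap problem has a Merlin--Arthur protocol, and $\mathrm{PSPACE}\subseteq\mathrm{MA}$. The reverse inclusion always holds.
\end{proof}

\section*{AI Disclosure}
The results and text of this paper were produced by an AI model (Claude). The proofs have not been refereed or formally verified.

\end{document}
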